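\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[The $3/2$ inequality and Seiberg--Witten invariants]{The $3/2$ inequality for $4$-manifolds with non-zero Seiberg--Witten invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed, smooth, spin $4$-manifold with $H_1=0$, $b_+>1$ and a non-zero Seiberg--Witten invariant satisfies $2\chi+3\sigma\ge 0$. In negative signature this is the $3/2$ conjecture for such manifolds, and the bound is sharp. More generally, the inequality holds whenever no two basic classes differ by a class of square $-4$. This extends to the smooth category a theorem of Taubes on minimal symplectic $4$-manifolds.

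The proof realises a product of two Seiberg--Witten moduli spaces as the fixed locus of a circle action on a moduli space of $U(2)$ monopoles with two spinors. Localisation in equivariant cohomology then restricts the edges of the polytope of basic classes.
\end{abstract}

\maketitle

\section{Introduction}

A basic question in the geography of smooth $4$-manifolds is whether an irreducible, simply-connected $4$-manifold must satisfy
\[
c_1^2(X) := 2\chi(X)+3\sigma(X)\ge 0
\]
(see \cite{fs2}). For spin manifolds, oriented so that $\sigma\le 0$, this is the {\em $3/2$ conjecture} $\chi\ge\frac32|\sigma|$ \cite[Problem 4.93]{kir}. Taubes proved the inequality for minimal symplectic manifolds with $b_+>1$, by representing the canonical class by a pseudo-holomorphic curve \cite{tau}. One expects the non-vanishing of the Seiberg--Witten invariant to be the real reason for it. However, without a symplectic form there are no curves, and much less has been known.

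For a spin manifold with $\sigma=-16p<0$, the inequality reads $b_+\ge 4p-1$. The $Pin(2)$-equivariant monopole map gives lower bounds between $2p+1$ and $2p+4$ \cite{fur,hlsx}. The same symmetry shows that the invariant of the spin structure itself is even when $b_+>3$ \cite{bar}, but this says nothing about other spin$^c$-structures. The relations of Mari\~no--Moore--Peradze \cite{mmp,fklm} bound $c_1^2$ from below in terms of the number of basic classes, and give no information once that number is large.

In this paper we prove the inequality for every spin manifold with $H_1=0$ and a non-zero Seiberg--Witten invariant. We also prove it for every non-spin manifold with $H_1=0$ and $b_+>1$ which the invariants show to be minimal by the usual criterion.

\subsection{Main results}

Throughout, $X$ is a closed, connected, oriented, smooth $4$-manifold with $H_1(X;\mathbb Z)=0$ and $b_+(X)>1$. Then $c_1^2(X)=4+4b_+(X)+\sigma(X)$, and spin$^c$-structures correspond to characteristic classes $K\in H^2(X;\mathbb Z)$. We call $K$ a {\em basic class} if $SW(K)\neq 0$. The set of basic classes is finite and invariant under $K\mapsto -K$ \cite{wit}.

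By the blowup formula \cite{fs1}, a non-minimal manifold with non-zero invariants has two basic classes whose difference has square $-4$. The standard way of proving minimality is to check that no such pair exists.

\begin{theorem}\label{thm:1}
Suppose that $X$ has a basic class and that no two basic classes $K,K'$ satisfy $(K-K')^2=-4$. Then
\[
|K\cdot K'|\le 2\chi(X)+3\sigma(X)
\]
for all basic classes $K,K'$. In particular, $2\chi(X)+3\sigma(X)\ge 0$.
\end{theorem}

The class $(K-K')/2$ is integral, so its square cannot be $-1$ if the intersection form is even. Hence we obtain:

\begin{theorem}\label{thm:2}
Suppose that $X$ is spin and has a basic class. Then $2\chi(X)+3\sigma(X)\ge 0$. Equivalently, if $\sigma(X)=-16p$ then $b_+(X)\ge 4p-1$.
\end{theorem}

Both results follow from a statement about the convex hull $\Pi(X)\subset H^2(X;\mathbb R)$ of the basic classes, which requires no minimality assumption.

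\begin{theorem}\label{thm:3}
If $K,K'$ are the endpoints of an edge of $\Pi(X)$, then $(K-K')^2\ge -4$. If $2\chi(X)+3\sigma(X)<0$, then every vertex of $\Pi(X)$ lies on an edge for which equality holds.
\end{theorem}

\begin{example}
Each of these results is sharp.

1. The elliptic surface $E(2p)$ is spin, has $\sigma=-16p$ and $b_+=4p-1$, and has basic classes. So the bound in Theorem \ref{thm:2} is attained for every $p\ge1$.

2. A simply-connected minimal surface of general type with $b_+>1$ has basic classes $\pm K_X$, which give equality in Theorem \ref{thm:1}.

3. For $K3\# n\overline{\mathbb{CP}}{}^2$ the polytope is the cube with vertices $\pm E_1\pm\dots\pm E_n$. Its edges have square $-4$ and its main diagonals have square $-4n$. So it is essential to restrict to edges in Theorem \ref{thm:3}.
\end{example}

\begin{corollary}
If $q\le p-2$, then the Seiberg--Witten invariants vanish for every smooth structure on $\#p\,K3\,\#\,q(S^2\times S^2)$. They also vanish for any counterexample to the $11/8$ conjecture with $H_1=0$, oriented so that $\sigma<0$.
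\end{corollary}
\begin{proof}
In the first case $b_+=3p+q<4p-1$. In the second case $1<b_+<3p$, where the lower bound comes from \cite{fur}. Now apply Theorem \ref{thm:2}.
\end{proof}

On the boundary of the allowed region, Theorem \ref{thm:1} shows that the basic classes behave like those of an elliptic surface:

\begin{corollary}
If $X$ is as in Theorem \ref{thm:1} and $2\chi(X)+3\sigma(X)=0$, then the basic classes span an isotropic subspace of $H^2(X;\mathbb R)$.
\end{corollary}

We make no claim about manifolds whose Seiberg--Witten invariants vanish, so the $3/2$ conjecture in full generality is not settled here. Nor do we show that the classes of square $-1$ produced by Theorem \ref{thm:3} are represented by spheres.

\subsection{Outline of the proof of the main results}

The steps are as follows.
\begin{itemize}
\item[(1)] A product of two monopole equations has an extra circle of symmetry. Localising with respect to this circle expresses an invariant as a Laurent polynomial in the equivariant parameter, and the negative powers have to cancel. A similar localisation appears in work of Baraglia \cite[\S\S4--5]{bar}, where the two equations live on the summands of a connected sum.
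\item[(2)] We put both equations on the same manifold $X$ and couple them, using a $U(2)$ connection and two spinors. The extra circle rotates the second spinor. Its fixed loci are products of Seiberg--Witten moduli spaces, indexed by pairs $(K_1',K_2')$ with a prescribed sum.
\item[(3)] Equations with several spinors usually have unbounded solutions \cite{bw,hw}. We show that when the number of spinors equals the rank, a large harmonic perturbation opens a gap in the possible values of the $L^2$-norm of the spinor. We keep only the solutions below the gap.
\item[(4)] Bubbling remains. We remove all lower Uhlenbeck strata by a perturbation, so no gluing theorem is needed. For this we add an auxiliary equation $z^n=0$. It multiplies the contributions of interest by $n$ and kills the torsion obstructions to removing the other fixed loci.
\item[(5)] If just one pair of basic classes contributes, then its contribution cannot have a pole. This gives an inequality (Theorem \ref{thm:loc}), which we apply to the vertices and edges of $\Pi(X)$.
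\end{itemize}

Circle actions on non-abelian monopole moduli spaces go back to Pidstrigach--Tyurin \cite{pt} and were developed by Feehan--Leness \cite{fl}. The $U(n)$ equations with one spinor were studied by Zentner \cite{zen}. The algebraic fact behind (3) is familiar from the theory of non-abelian vortices \cite{ht}. On a projective surface, the counterpart of our moduli space is a Quot scheme, and its localisation to products of Seiberg--Witten invariants appears in \cite{op,lim}.

\subsection{Structure of the paper}

In Section \ref{sec:eq} we introduce the equations and prove the gap and compactness results. In Section \ref{sec:pert} we construct perturbations and use them to empty the lower strata. Section \ref{sec:loc} contains the localisation argument. In Section \ref{sec:poly} we deduce Theorems \ref{thm:1} and \ref{thm:3}.

\section{Monopoles with two spinors}\label{sec:eq}

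For a characteristic class $K$, set $d(K)=(K^2-c_1^2(X))/4$. The space of irreducible abelian configurations modulo gauge has the homotopy type of $\mathbb{CP}^\infty$. For any perturbation without reducible solutions, the Seiberg--Witten moduli space defines a class in $H_{d(K)}(\mathbb{CP}^\infty;\mathbb Z)$. This class is $SW(K)[\mathbb{CP}^{d(K)/2}]$ if $d(K)$ is even and non-negative, and is zero otherwise. So it vanishes unless $K$ is basic.

Fix characteristic classes $K_1,K_2$ and a class $f\in H^2(X;\mathbb Z)$. Set
\begin{equation}\label{equ:nu}
a=\frac{K_1-K_2}{2},\qquad e=\frac{d(K_1)+d(K_2)}{2},\qquad \nu=e+a\cdot(f-a).
\end{equation}
Let $S^\pm$ be the spinor bundles of $K_1$. Let $N$ and $\Lambda$ be Hermitian line bundles with first Chern classes $-f$ and $f-a$. Fix a metric on $X$ and smooth connections on these bundles. Put $F=\mathbb C\oplus N$ and
\[
W^\pm=S^\pm\otimes F=W_1^\pm\oplus W_2^\pm .
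\]
For $k\in\mathbb Z$, let $E_k$ be the Hermitian bundle of rank $2$ with $\det E_k=\Lambda$ and $c_2(E_k)=k$. We call $k$ the {\em level}.

Fix $q>4$. A {\em configuration} is a pair $(A,\Phi)$ of class $L^q_1$. Here $A$ is a unitary connection on $E_k$ whose determinant differs from the fixed connection on $\Lambda$ by a coclosed form, and $\Phi=(\Phi_1,\Phi_2)$ is a section of $W^+\otimes E_k$. Let $\mathcal G$ be the group of unitary automorphisms of $E_k$ of class $L^q_2$ with constant determinant. Since $H^1(X;\mathbb Z)=0$, this partial gauge fixing does not change the quotient space. The circle $T$ acts by $t(A,\Phi_1,\Phi_2)=(A,\Phi_1,t\Phi_2)$.

Let $\mathfrak h$ be the bundle of Hermitian endomorphisms of $S^+\otimes E_k$ whose partial trace over $S^+$ vanishes. Clifford multiplication $\rho$ identifies $\Lambda^+\otimes\mathfrak u(E_k)$ with $\mathfrak h$. We normalise it so that
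\begin{equation}\label{equ:weitz}
D_A^*D_A=\nabla_A^*\nabla_A+\mathcal R+\rho(F_A^+),
\end{equation}
where $\mathcal R$ depends only on the fixed data. Define $\mu(\Phi)\in\mathfrak h$ by $\langle h,\mu(\Phi)\rangle=\langle h\Phi,\Phi\rangle$ for all $h\in\mathfrak h$. Choose a non-zero harmonic self-dual $2$-form $\eta$ and put $\hat\eta=\rho(i\eta)\otimes 1$. For $r\ge1$ we consider the equations
\begin{equation}\label{equ:main}
D_A\Phi=0,\qquad \rho(F_A^+)=\mu(\Phi)-r\hat\eta .
\end{equation}

A configuration is {\em split} if there is a parallel orthogonal splitting $E_k=L_1\oplus L_2$ such that $\Phi_i$ is a section of $W_i^+\otimes L_i$. Its {\em type} is the pair $(K_1',K_2')$ of characteristic classes of $W_1\otimes L_1$ and $W_2\otimes L_2$. Writing $a'=(K_1'-K_2')/2$, we have $c_1(L_1)-c_1(L_2)=a'-f$ and therefore
\begin{equation}\label{equ:level}
K_1'+K_2'=K_1+K_2,\qquad 4k=(a-f)^2-(a'-f)^2 .
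\end{equation}
In particular the type $(K_1,K_2)$ occurs at level $0$. For a split configuration, (\ref{equ:main}) is a pair of perturbed Seiberg--Witten equations for $K_1'$ and $K_2'$. By the maximum principle, a solution of either one satisfies
\begin{equation}\label{equ:c0}
|\Phi_i|^2\le C_0r,
\end{equation}
with $C_0$ independent of $r$ and of the type.

\begin{lemma}\label{lem:index}
At a split configuration of type $(K_1,K_2)$, the off-diagonal part of the linearised equations, with gauge fixing, has complex index $\nu$. The expected dimension of the moduli space of (\ref{equ:main}) at level $k$ is $2e+2\nu+4k$.
\end{lemma}
\begin{proof}
Up to compact terms, the off-diagonal part is the sum of three operators. These are the Dirac operators of $W_1\otimes L_2$ and $W_2\otimes L_1$, and the operator $d^*+d^+$ coupled to $L_1\otimes L_2^{-1}$. The sum of their complex indices is
\[
\frac{(K_2+2f)^2-\sigma}{8}+\frac{(K_1-2f)^2-\sigma}{8}-(a-f)^2-1-b_+=\nu .
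\]
The diagonal part has real index $d(K_1)+d(K_2)=2e$. Increasing $k$ by one increases the index of the anti-self-duality operator by $8$. It decreases the real index of each of the two coupled Dirac operators by $2$.
\end{proof}

Put $\psi=\Phi/\sqrt{1+|\Phi|^2}$. We regard $\psi$ as a homomorphism $(W^+)^*\to E_k$, so that $\psi\psi^*\in\mathrm{End}(E_k)$. Define
\[
\theta(\Phi)=\|\psi_1\|^2\,\|\psi_2\|^2\int_X\det(\psi\psi^*).
\]
Norms without a subscript are $L^2$-norms. Let $\mathcal U$ be the set of configurations with
\[
\theta(\Phi)>0\quad\text{and}\quad\|\Phi\|^2<r^{3/2}.
\]

Suppose that $(g,t)\in\mathcal G\times T$ fixes a point of $\mathcal U$. Then $g$ is parallel, $g\Phi_1=\Phi_1$ and $g\Phi_2=t^{-1}\Phi_2$. If $t=1$ then $g=1$, because $\Phi$ spans $E_k$ at some point. If $t\ne1$, then the eigenspaces of $g$ split the configuration. So $\mathcal G$ acts freely on $\mathcal U$. On the quotient, $T$ fixes the split configurations and acts freely on the others.

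\begin{lemma}\label{lem:gap}
For all sufficiently large $r$, independently of $k$, every solution of (\ref{equ:main}) with $\|\Phi\|^2\le r^{3/2}$ lies in $\mathcal U$.
\end{lemma}
\begin{proof}
We write $C$ for constants independent of $r$ and $k$. By (\ref{equ:weitz}), a solution satisfies
\[
0=\|\nabla_A\Phi\|^2+\int_X\langle\mathcal R\Phi,\Phi\rangle+\int_X\langle\rho(F_A^+),\rho(F_A^+)+r\hat\eta\rangle .
\]
Since $\eta$ is closed and self-dual, $\int_X\langle\rho(F_A^+),\hat\eta\rangle$ is a fixed multiple of $c_1(\Lambda)\cdot[\eta]$. Hence
\begin{equation}\label{equ:energy}
\|\nabla_A\Phi\|^2+\|\mu(\Phi)-r\hat\eta\|^2\le C(\|\Phi\|^2+r).
\end{equation}

Let $\pm\lambda$, with $\lambda\ge0$, be the eigenvalues of $\rho(i\eta)$. By unique continuation, $\lambda$ vanishes only on a set of measure zero. Call a point {\em good} if $\lambda>r^{-1/8}$ and the operator norm of $\mu(\Phi)-r\hat\eta$ is at most $r\lambda/2$. If $\|\Phi\|^2\le r^{3/2}$, then by (\ref{equ:energy}) the set $B$ of remaining points has
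\[
\mathrm{vol}(B)\le \mathrm{vol}\{\lambda\le r^{-1/8}\}+Cr^{-1/4}.
\]
This tends to zero as $r\to\infty$.

At a good point, decompose $\Phi=(\alpha,\beta)$ along the eigenlines of $\rho(i\eta)$, with $\alpha,\beta\in\mathrm{Hom}(F^*,E_k)$. Then
\[
\mu(\Phi)=\begin{pmatrix}\frac12(\alpha\alpha^*-\beta\beta^*)&\alpha\beta^*\\ \beta\alpha^*&\frac12(\beta\beta^*-\alpha\alpha^*)\end{pmatrix}.
\]
So $r\lambda\le\alpha\alpha^*-\beta\beta^*\le3r\lambda$ and $|\beta\alpha^*|_{op}\le r\lambda/2$. As $\alpha$ is a {\em square} matrix, it is invertible, with $|\alpha^{-1}|_{op}\le(r\lambda)^{-1/2}$. It follows that $|\beta|_{op}^2\le r\lambda/4$ and $|\alpha|_{op}^2\le4r\lambda$. Thus $|\Phi|^2\le Cr$ at good points, and the existence of a good point gives $\theta(\Phi)>0$.

Finally, the Kato and Sobolev inequalities and (\ref{equ:energy}) give
\[
\|\Phi\|^2\le Cr+\mathrm{vol}(B)^{1/2}\|\Phi\|_{L^4}^2\le Cr+C\,\mathrm{vol}(B)^{1/2}(\|\Phi\|^2+r).
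\]
For large $r$ this yields $\|\Phi\|^2\le Cr<r^{3/2}$.
\end{proof}

From now on we fix $r$ so large that Lemma \ref{lem:gap} holds and $17C_0r\,\mathrm{vol}(X)<r^{3/2}$.

We write $(A_j,\Phi_j)\Rightarrow(A,\Phi)$, for configurations of possibly different levels, if the following holds. There is a finite set $Z\subset X$, and there are unitary isomorphisms $g_j$ of determinant $1$ between the relevant bundles over $X\setminus Z$, such that
\[
g_j(A_j,\Phi_j)\to(A,\Phi)\text{ in }C^0_{loc}(X\setminus Z),\qquad g_j\Phi_j\to\Phi\text{ in }L^2(X).
\]
The functions $\theta$ and $\|\Phi\|$ are continuous for this convergence.

\begin{lemma}\label{lem:uhl}
Let $(A_j,\Phi_j)$ be configurations of levels $k_j\le0$ for which
\[
\|\Phi_j\|,\qquad \|D_{A_j}\Phi_j\|_{L^\infty},\qquad\|\rho(F_{A_j}^+)-\mu(\Phi_j)\|_{L^\infty}
\]
are bounded. Then:
\begin{itemize}
\item[(1)] The $k_j$ are bounded. Along a subsequence, $k_j=k$ and $(A_j,\Phi_j)\Rightarrow(A,\Phi)$, where the limit has level $k'\le k$. The convergence is also weak convergence in $L^q_{1,loc}(X\setminus Z)$. If $k'=k$, we can take $Z=\emptyset$.
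\item[(2)] If the configurations are split, then only finitely many types occur. They are bounded in $L^q_1$ once the connections on $L_1,L_2$ are put in Coulomb gauge.
\end{itemize}
\end{lemma}
\begin{proof}
We first bound the spinor, dropping the index $j$. Let $w=(1+|\Phi|^2)^m$ with $m\ge0$, and pair (\ref{equ:weitz}) with $w\Phi$. We have $\langle\mu(\Phi)\Phi,\Phi\rangle\ge0$ and $\mathrm{Re}\langle\nabla_A\Phi,dw\otimes\Phi\rangle\ge0$, so
\[
\int_X w|\nabla_A\Phi|^2\le C\int_X w|\Phi|^2+\mathrm{Re}\int_X\langle D_A\Phi,D_A(w\Phi)\rangle .
\]
The last term is at most $C_m\int_X w|\nabla_A\Phi|$. Hence $\int_X w|\nabla_A\Phi|^2\le C_m\int_X w(1+|\Phi|^2)$. For $v=(1+|\Phi|^2)^{(m+1)/2}$ this gives $\|dv\|\le C_m\|v\|$, and so $\|v\|_{L^4}\le C_m\|v\|$. Taking $m+1=1,2,4,\dots$ bounds $\Phi$ in $L^s$ for every $s<\infty$. The case $m=0$ also bounds $\|\nabla_A\Phi\|$.

It follows that $F^+_{A_j}$ is bounded in $L^q$. By the Chern--Weil formula, the $k_j$ are bounded below and $\|F_{A_j}\|$ is bounded. We now apply Uhlenbeck's compactness and removable singularity theorems \cite{u1,u2}, as in \cite[\S4.4]{dk}. See \cite[\S3]{kro} for the case where $F^+$ is bounded rather than zero. They give a subsequence of the $A_j$ which converges weakly in $L^q_{1,loc}$ off a finite set $Z$, and the limit extends to an $L^q_1$ connection on some $E_{k'}$. The determinant connections are bounded in $L^q_1(X)$, so the gauge transformations can be taken to have determinant $1$. The $L^q$ bound prevents $|F^+|^2$ from concentrating. So each point at which $|F|^2$ concentrates lowers $c_2$ by a positive integer.

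Elliptic estimates for $D_{A_j}$ give weak $L^q_{1,loc}$ convergence of the spinors off $Z$. The $L^s$ bounds give convergence in $L^2(X)$. The limit lies in $L^2_1(X)$ and $D_A\Phi$ is bounded, so it lies in $L^q_1(X)$. This proves (1).

For (2), the curvature of $L_i$ is bounded in $L^2$, so there are finitely many possibilities for $c_1(L_i)$. Its self-dual part is bounded in $L^q$, and the claim follows from the elliptic estimates for $d^*+d^+$ and the Dirac operator.
\end{proof}

\section{Perturbations and the lower strata}\label{sec:pert}

Call the triple $(K_1,K_2,f)$ {\em isolated} if $K_1,K_2$ are basic and
\begin{equation}\label{equ:iso}
(a'-f)^2<(a-f)^2
\end{equation}
for every other ordered pair $(K_1',K_2')$ of basic classes with $K_1'+K_2'=K_1+K_2$. By (\ref{equ:level}), this says that $(K_1,K_2)$ is the only type of level at most $0$ which consists of two basic classes.

In this section we assume that the triple is isolated and that $\nu\ge1$. Note that $e$ is then a non-negative integer.

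We add an unknown $z\in\mathbb C$, on which the groups act trivially, and finitely many equations. Let $\mathcal C_k$ be the space of triples $x=(A,\Phi,z)$ of level $k$. We keep the meaning of $\mathcal U$, and we extend $\Rightarrow$ by asking that $z_j\to z$. Set
\[
\mathcal Y_k=L^q(W^-\otimes E_k)\oplus L^q(\mathfrak h)\oplus\mathbb C\oplus V_1\oplus V_2,\qquad V_1=\mathbb C^e,\quad V_2=\mathbb C^{\nu-1}.
\]
An element $(g,t)\in\mathcal G\times T$ acts on $V_1$ by $t\det g$ and on $V_2$ by $t$. For an integer $n\ge1$, to be chosen later, define
\[
s(x)=\big(D_A\Phi,\ \rho(F_A^+)-\mu(\Phi)+r\hat\eta,\ z^n,\ 0,\ 0\big).
\]
By Lemma \ref{lem:index}, $s$ induces a Fredholm section over $\mathcal U/\mathcal G$ whose index at level $k$ is
\begin{equation}\label{equ:dim}
2+4k.
\end{equation}

An {\em admissible perturbation} is a collection $\pi$ of smooth $\mathcal G\times T$-equivariant maps $\mathcal C_k\to\mathcal Y_k$, for $k\le0$, such that:
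\begin{itemize}
\item[(1)] the values of $\pi$ are uniformly bounded in $L^\infty$,
\item[(2)] $\pi$ vanishes outside $\mathcal U$,
\item[(3)] if $x_j\Rightarrow x$ by means of isomorphisms $g_j$, then $g_j\pi(x_j)\to\pi(x)$ in $L^q$.
\end{itemize}
By (3), $\pi$ is a compact map on each $\mathcal C_k$. So $s+\pi$ is Fredholm of index (\ref{equ:dim}). Let $\mathcal M_k(\pi)$ be the set of $\mathcal G$-orbits of zeros of $s+\pi$ of level $k$ with $\|\Phi\|^2\le r^{3/2}$.

\begin{lemma}\label{lem:cpt}
We have $\mathcal M_k(\pi)\subset\mathcal U/\mathcal G$. Let $\pi_j\to\pi$ in a finite dimensional space of admissible perturbations, and let $[x_j]\in\mathcal M_k(\pi_j)$. Then a subsequence satisfies $x_j\Rightarrow x$, with $[x]\in\mathcal M_{k'}(\pi)$ for some $k'\le k$. If $k'=k$, the convergence is in $L^q_1$ after gauge transformations. If the $x_j$ are split, we can take $k'=k$ and $x$ split.
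\end{lemma}
\begin{proof}
A zero outside $\mathcal U$ solves (\ref{equ:main}), so the first claim follows from Lemma \ref{lem:gap}. The rest follows from Lemma \ref{lem:uhl} and property (3). When $Z=\emptyset$, the non-linear terms and the perturbations converge in $L^q$. So the elliptic estimate in Coulomb gauge relative to the limit gives strong convergence.
\end{proof}

The next lemma provides a large supply of admissible perturbations.

\begin{lemma}\label{lem:ext}
Let $\mathcal K\subset\bigsqcup_{k\le0}\mathcal C_k$ be $T$-invariant and compact in the $C^0$ topology. Let $\pi_0$ be a map on $\mathcal K$ with values in the corresponding $\mathcal Y_k$. Assume that:
\begin{itemize}
\item $\pi_0$ is continuous from $C^0$ to $L^q$ and is bounded pointwise by $b$;
\item $\pi_0$ vanishes outside $\mathcal U$;
\item $\pi_0(\gamma x)=\gamma\pi_0(x)$ whenever $\gamma\in\mathcal G\times T$ and $x,\gamma x\in\mathcal K$.
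\end{itemize}
Then for every $\epsilon>0$ there is an admissible perturbation $\pi$, bounded pointwise by $3b$, such that $\|\pi-\pi_0\|_{L^q}\le\epsilon$ on $\mathcal K$.
\end{lemma}
\begin{proof}
Fix $y=(A_y,\Phi_y,z_y)\in\mathcal U$, of level $l$. For any $x=(A,\Phi,z)$, of any level $k$, consider the functional
\[
\mathcal E(u)=\|\nabla u\|^2+\|u\psi_y-\psi\|^2,\qquad u\in L^2_1(\mathrm{Hom}(E_l,E_k)),
\]
where $\nabla$ is induced by $A_y$ and $A$. Since $\psi_y\psi_y^*$ is positive definite on some open set, the Kato, Poincar\'e and Sobolev inequalities give
\begin{equation}\label{equ:coer}
\|u\|_{L^4}^2\le C_y(\|\nabla u\|^2+\|u\psi_y\|^2),
\end{equation}
with $C_y$ independent of $x$. So $\mathcal E$ has a unique minimiser $u=u_y(x)$, which is the unique solution of
\begin{equation}\label{equ:el}
\nabla^*\nabla u+u\psi_y\psi_y^*=\psi\psi_y^* .
\end{equation}
It depends smoothly on $x$ as an element of $L^q_2$. We have $u_y(gx)=gu_y(x)$ for $g\in\mathcal G$, and $u_y(y)=1$.

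Suppose that $x_j\Rightarrow x$. By (\ref{equ:coer}), the $u_y(x_j)$ are bounded in $L^4$ and have covariant derivatives bounded in $L^2$. So a subsequence of $g_ju_y(x_j)$ converges weakly in $L^2_{1,loc}(X\setminus Z)$ and strongly in $L^2(X)$. The limit lies in $L^2_1(X)$ and satisfies (\ref{equ:el}) weakly off $Z$. Sections supported off $Z$ are dense in $L^2_1(X)$, so the limit is $u_y(x)$. Thus $g_ju_y(x_j)\to u_y(x)$ in $L^2$.

Put $\tilde u=\sqrt3\,u/\sqrt{1+|u|^2}$, where $|u|$ is the Hilbert--Schmidt norm. Then $|\tilde u|\le\sqrt3$. If either $u$ or $\tilde u$ is unitary, the two are equal. For a bounded $\xi\in\mathcal Y_l$, define $\sigma_{y,\xi}(x)\in\mathcal Y_k$ as follows. Apply $\tilde u$ to the first component of $\xi$, apply $h\mapsto\tilde uh\tilde u^*$ to the second, multiply the $V_1$ component by the mean value of $\det\tilde u$, and leave the other components unchanged. The map $\sigma_{y,\xi}$ is smooth and $\mathcal G$-equivariant. It satisfies (3), is bounded by $3\|\xi\|_{L^\infty}$, and takes the value $\xi$ at $y$.

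Next define
\[
\delta_y(x)=\mathcal E(u)+\|\tilde u^*\tilde u-1\|^2+|z-z_y|^2+(\theta(\Phi)-\theta(\Phi_y))^2+(\|\Phi\|^2-\|\Phi_y\|^2)^2,
\]
where $u=u_y(x)$. By (\ref{equ:el}) we have $\mathcal E(u)=\|\psi\|^2-\mathrm{Re}\int_X\langle u\psi_y,\psi\rangle$. So $\delta_y$ is smooth, $\mathcal G$-invariant and continuous for $\Rightarrow$. If $\delta_y(x)=0$, then $u$ is a parallel unitary isomorphism carrying $y$ to $x$, and $\det u$ is constant by the gauge condition on determinants. So $\delta_y$ vanishes exactly on the $\mathcal G$-orbit of $y$. Moreover $\{\delta_y<c\}\subset\mathcal U$ for small $c$.

The set $\mathcal K_\epsilon=\{y\in\mathcal K:\|\pi_0(y)\|_{L^q}\ge\epsilon\}$ is compact and lies in $\mathcal U$. For $y\in\mathcal K_\epsilon$, put $\sigma_y=\sigma_{y,\pi_0(y)}$. This agrees with $\pi_0$ at the points of $\mathcal K$ where $\delta_y=0$. By compactness of $\mathcal K$ there is $c_y>0$ such that $\{\delta_y<2c_y\}\subset\mathcal U$ and
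\[
\|\sigma_y-\pi_0\|_{L^q}<\epsilon\quad\text{on }\mathcal K\cap\{\delta_y<2c_y\}.
\]
Cover $\mathcal K_\epsilon$ by finitely many sets $\{\delta_{y_i}<c_{y_i}\}$. Let $\chi_i$ be a smooth function of $\delta_{y_i}$ with values in $[0,1]$, equal to $1$ below $c_{y_i}$ and to $0$ above $2c_{y_i}$. Put $\varphi_i=\chi_i\prod_{j<i}(1-\chi_j)$. Then $\sum\varphi_i\le1$, with equality on $\mathcal K_\epsilon$. Hence $\sum\varphi_i\sigma_{y_i}$ is within $\epsilon$ of $\pi_0$ on $\mathcal K$. It has all the required properties except $T$-equivariance, which we obtain by averaging over $T$.
\end{proof}

If $K$ is not basic, its moduli space need not be empty, and its Bauer--Furuta class may be a non-zero torsion element. The following lemma is the reason for the equation $z^n=0$.

\begin{lemma}\label{lem:kill}
Let $\mathcal S:H\to\mathcal Y$ be one of the two abelian monopole maps occurring in a split configuration. Here $H$ consists of pairs $(\alpha,\phi)$ of class $L^q_1$, where $\alpha$ is a coclosed imaginary $1$-form and $\phi$ is a spinor. Suppose that $\mathcal S$ has no reducible zeros and that its characteristic class is not basic. Then there is $n_0\ge1$ such that, for every positive multiple $n$ of $n_0$, there is an $S^1$-equivariant map $\varpi:H\times\mathbb C\to\mathcal Y\oplus\mathbb C$ with the following properties:
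\begin{itemize}
\item[(1)] $\varpi$ is bounded, and is continuous from $C^0$ to $C^0$;
\item[(2)] for some $\delta>0$, $\varpi$ vanishes unless $\delta\le\|\phi\|_{C^0}\le4\sqrt{C_0r}$, and the zeros of $\mathcal S$ also lie in this range;
\item[(3)] $(\mathcal S,z^n)+\varpi$ has no zeros.
\end{itemize}
\end{lemma}
\begin{proof}
We use finite dimensional approximation, as in \cite{bf}. Write $\mathcal S=\ell+\kappa$, where $\ell$ is linear and Fredholm, and $\kappa$ is a polynomial of order zero. The zero set of $\mathcal S$ is compact. By (\ref{equ:c0}), for suitable $\delta$ and $R$ it lies in the interior of
\[
\mathcal N=\{2\delta\le\|\phi\|_{C^0}\le2\sqrt{C_0r},\ \|\alpha\|_{C^0}\le R\}.
\]
Let $\chi:H\to[0,1]$ be invariant, $C^0$-continuous and equal to $1$ on $\mathcal N$. Choose it to vanish unless $\delta\le\|\phi\|_{C^0}\le4\sqrt{C_0r}$ and $\|\alpha\|_{C^0}\le2R$.

Choose equivariant finite rank operators $P_j$ on continuous sections, with smooth images, converging strongly to the identity. We claim that for large $j$ and all $\lambda\in[0,1]$, the zeros of $\mathcal S+\lambda\chi(P_j-1)\kappa$ lie in the interior of $\mathcal N$. If not, we get a sequence of zeros which lie in the support of $\chi$ but not in the interior of $\mathcal N$. They are bounded in $L^q_1$. So a subsequence converges in $C^0$ to a zero of $\mathcal S$ outside the interior of $\mathcal N$, which is impossible.

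Fix such a $P=P_j$ and put $\mathcal S_P=\mathcal S+\chi(P-1)\kappa$. Let $Y_0$ be a finite dimensional invariant space of smooth sections which contains the image of $P$ and satisfies $Y_0+\mathrm{im}\,\ell=\mathcal Y$. Put $H_0=\ell^{-1}(Y_0)$ and $U=\mathcal N\cap H_0$. Then $\mathcal S_P$ maps $U$ to $Y_0$ and has no zeros on $\partial U$. It defines a section of an oriented vector bundle over $U/S^1$, which is the product of a disc and a complex projective space.

The relative Euler class of this section is Poincar\'e dual to the class of the Seiberg--Witten moduli space, so it vanishes. The relative stable cohomotopy Euler class lies in a finitely generated group on which the Hurewicz map is a rational isomorphism. It therefore has some finite order $n_0$. Taking the product with $z\mapsto z^n$ on the unit disc $D$ multiplies this class by $n$, and so kills it when $n_0$ divides $n$.

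By enlarging $Y_0$ we may assume that the dimension of the base is less than twice the rank of the bundle minus two. In this range the stable cohomotopy Euler class is the only obstruction to extending a nowhere zero section from the boundary \cite[Part II, \S4]{cj}. So there is an equivariant map $\varpi':U\times D\to Y_0\oplus\mathbb C$, zero on the boundary, such that $(\mathcal S_P,z^n)+\varpi'$ has no zeros on $U\times D$.

By the Tietze theorem and averaging, extend $\varpi'$ to a bounded, equivariant, $C^0$-continuous map $H\times\mathbb C\to Y_0\oplus\mathbb C$ which vanishes outside $\mathcal N\times D$. Set $\varpi=\chi(P-1)\kappa+\varpi'$. A zero of $(\mathcal S,z^n)+\varpi$ must lie in $\mathcal N\times D$, by the choice of $P$. There the equation forces $\ell(\alpha,\phi)\in Y_0$. So the zero lies in $U\times D$, which is impossible.
\end{proof}

\begin{proposition}\label{prop:clear}
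There are an integer $n\ge1$ and an admissible perturbation $\pi$ such that $\mathcal M_k(\pi)=\emptyset$ for all $k<0$.
\end{proposition}
\begin{proof}
We first remove the split solutions. Call a type of negative level {\em relevant} if both of its abelian equations have solutions. By (\ref{equ:c0}), any pair of such solutions has $\|\Phi\|^2\le r^{3/2}$. So Lemma \ref{lem:gap} shows that neither equation has a reducible solution, and Lemma \ref{lem:uhl} shows that there are finitely many relevant types.

Since the triple is isolated, each relevant type $\tau$ contains a class which is not basic. Choose such a class and apply Lemma \ref{lem:kill} to it, using one value of $n$ for all $\tau$. This gives maps $\varpi_\tau$. Let $b>0$ be a common pointwise bound for them.

Let $\mathcal K$ be the set of split triples of negative level, in abelian Coulomb gauge, with $\|\Phi\|^2\le r^{3/2}$ and $\|s(x)\|_{L^\infty}\le3b$. By Lemma \ref{lem:uhl}, it is compact in $C^0$ and bounded in $L^q_1$. For relevant $\tau$, let $\mathcal K_\tau\subset\mathcal K$ be the closed set of triples of type $\tau$ such that:
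\begin{itemize}
\item the spinor of the chosen factor lies in the range of Lemma \ref{lem:kill}(2);
\item the other factor solves its Seiberg--Witten equations.
\end{itemize}
On $\mathcal K_\tau$, one spinor is non-zero. The other is non-zero on a dense set, by unique continuation. So $\theta>0$ on $\mathcal K_\tau$. Also $|\Phi|^2\le17C_0r$ there. Hence $\mathcal K_\tau\subset\mathcal U$.

Choose a continuous function $\beta:\mathcal K\to[0,1]$, invariant under $T$ and the constant gauge transformations of $L_1$ and $L_2$, which equals $1$ on each $\mathcal K_\tau$ and vanishes outside $\mathcal U$. Define $\pi_0=\beta\varpi_\tau$ on triples of relevant type $\tau$, acting on the equations of the chosen factor and on the equation for $z$. Define $\pi_0=0$ on the other types.

Then $s+\pi_0$ has no zeros on $\mathcal K$. This is clear for types which are not relevant. At a zero of relevant type $\tau$, the other factor solves its equations. If the zero lies in $\mathcal K_\tau$, we contradict Lemma \ref{lem:kill}(3). If it does not, then $\varpi_\tau$ vanishes there, and we contradict Lemma \ref{lem:kill}(2).

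Along a $C^0$-convergent sequence in $\mathcal K$, the values of $s$ converge weakly in $L^q$. So $\|s+\pi_0\|_{L^q}$ has a positive lower bound on $\mathcal K$. Apply Lemma \ref{lem:ext} with $\epsilon$ smaller than this bound. We obtain an admissible $\pi$, bounded by $3b$, such that $s+\pi$ has no zeros on $\mathcal K$. Every split point of $\mathcal M_k(\pi)$ with $k<0$ would be represented in $\mathcal K$. So there are no such points. By Lemma \ref{lem:cpt}, this remains true after any sufficiently small change of $\pi$ within a finite dimensional space of admissible perturbations.

We now remove the remaining solutions, working upwards in the level. Let $k<0$ be the lowest level with $\mathcal M_k(\pi)\ne\emptyset$. By Lemma \ref{lem:cpt} this space is compact, and $\mathcal G\times T$ acts freely on its points. Applying Lemma \ref{lem:ext} to a single $T$-orbit, we see that the values of admissible perturbations at such a point are dense in $\mathcal Y_k$. By compactness there are admissible $\pi_1,\dots,\pi_m$ which span the cokernel of the linearisation at every point of $\mathcal M_k(\pi)$.

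Consider the zeros $(x,v)$ of $s+\pi+\sum v_i\pi_i$ near $\mathcal M_k(\pi)\times\{0\}$. Modulo $\mathcal G\times T$, they form a manifold of dimension
\[
m+(2+4k)-1<m .
\]
By Sard's theorem there are arbitrarily small $v\in\mathbb R^m$ outside its image. For such $v$, Lemma \ref{lem:cpt} shows that there are no solutions of level at most $k$. Replace $\pi$ by $\pi+\sum v_i\pi_i$ and repeat. The process ends after finitely many steps.
\end{proof}

\section{A localisation formula for pairs of basic classes}\label{sec:loc}

\begin{theorem}\label{thm:loc}
If the triple $(K_1,K_2,f)$ is isolated, then
\[
\frac{d(K_1)+d(K_2)}{2}+a\cdot(f-a)\le0,\qquad\text{where } a=\frac{K_1-K_2}{2}.
\]
\end{theorem}
\begin{proof}
Suppose that $\nu\ge1$, and choose $n$ and $\pi$ as in Proposition \ref{prop:clear}. By Lemma \ref{lem:cpt}, $\mathcal M=\mathcal M_0(\pi)$ is compact. It is the zero set of a $T$-equivariant Fredholm section of index $2$ over the level $0$ part of $\mathcal U/\mathcal G$.

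Up to compact and finite dimensional terms, the linearisation is the sum of the anti-self-duality operator and a complex linear Dirac operator. Its determinant line is therefore orientable over the space of all configurations with trivial stabiliser \cite{don}. We fix an orientation.

We use the localisation formula in its virtual form \cite{gp}, and recall how it is obtained in this setting. Finitely many of the maps $\sigma_{y,\xi}$ from the proof of Lemma \ref{lem:ext} span the cokernels along $\mathcal M$. Replacing them by Fej\'er means for the action of $T$, we get a finite dimensional $T$-invariant space $V$ of $\mathcal G$-equivariant maps with the same property. Near $\mathcal M\times\{0\}$, the set
\[
Y=\{([x],v)\in\mathcal U/\mathcal G\times V:(s+\pi)(x)=v(x)\}
\]
is a $T$-manifold of dimension $\dim V+2$. An orientation of $V$ orients $Y$, and $\mathcal M$ is the zero set of the projection $Y\to V$.

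Pull back to $Y$ an equivariant Thom class of $V$ with small support. The result has compact support, and its integral lies in $H^{-2}_T(pt;\mathbb Q)=0$. The localisation theorem \cite{ab} then gives
\begin{equation}\label{equ:loc}
0=\sum_\tau\int_{[\mathcal M_\tau]}\frac1{e_T(N_\tau)}\ \in\ \mathbb Q[y,y^{-1}],
\end{equation}
where $y$ generates $H^2_T(pt)$. The sum is over types of level $0$. The class $[\mathcal M_\tau]$ is the localised Euler class of the $T$-fixed part of the section, and $N_\tau$ is the index bundle of the moving part of the linearisation.

We evaluate the terms. Let $\tau=(K_1',K_2')$. The split configurations of type $\tau$ in $\mathcal U/\mathcal G$ form an open subset of
\[
\mathcal B_\tau=\mathcal B^*(K_1')\times\mathcal B^*(K_2')\times\mathbb C\simeq\mathbb{CP}^\infty\times\mathbb{CP}^\infty,
\]
where $\mathcal B^*$ denotes the space of irreducible abelian configurations modulo gauge. The class $N_\tau$ is defined over all of $\mathcal B_\tau$, and it does not depend on the compact perturbation $\pi$. So the term in (\ref{equ:loc}) depends only on the image of $[\mathcal M_\tau]$ in $H_*(\mathcal B_\tau;\mathbb Q)$. By Lemma \ref{lem:cpt}, the split zeros of $s+\lambda\pi$, $0\le\lambda\le1$, form a compact set. Hence we may compute this image with $\pi=0$.

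A split configuration is fixed by the elements $(\mathrm{diag}(1,t^{-1}),t)$ of $\mathcal G\times T$. These act trivially on $V_1$. They act with weight $\pm1$ on $V_2$ and on all the off-diagonal terms. So the fixed part of $s$ is the product of the two abelian monopole maps, the map $z^n$, and the zero section of the bundle associated to $V_1$. This bundle is a sum of $e$ copies of a line bundle with first Chern class $\pm(x_1+x_2)$, where $x_1,x_2$ are the standard generators of $H^2(\mathcal B_\tau)$.

If one of the two abelian equations has no solutions, then $[\mathcal M_\tau]=0$. Otherwise neither has reducible solutions, by Lemma \ref{lem:gap}, and
\[
[\mathcal M_\tau]=\pm n\,(x_1+x_2)^e\cap\big([M(K_1')]\times[M(K_2')]\big),
\]
where $[M(K)]$ is the class of the Seiberg--Witten moduli space. This vanishes unless $K_1'$ and $K_2'$ are both basic. As the triple is isolated, only $\tau=(K_1,K_2)$ contributes to (\ref{equ:loc}).

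For this type, $[\mathcal M_\tau]$ has degree zero. By Lemma \ref{lem:index}, $N_\tau$ has complex rank $\nu-(\nu-1)=1$. Its weights are $\pm1$, so $e_T(N_\tau)$ restricts to $\pm y$ at a point. Thus (\ref{equ:loc}) becomes
\[
0=\pm n\binom{e}{d(K_1)/2}SW(K_1)\,SW(K_2)\,y^{-1}.
\]
This is a contradiction, since $K_1$ and $K_2$ are basic.
\end{proof}

\section{The polytope of basic classes}\label{sec:poly}

We first apply Theorem \ref{thm:loc} with $K_1=K_2$, in order to place all the basic classes on one quadric. This is the simple type property. For the symplectic case see \cite{tau}, and for versions mod $2$ see \cite{kny,bar}.

\begin{lemma}\label{lem:quadric}
Every basic class satisfies $K^2=c_1^2(X)$.
\end{lemma}
\begin{proof}
Consider the basic classes of maximal square, and let $K$ be a vertex of their convex hull. Suppose that $K\pm a'$ are both basic, with $a'\ne0$. Then
\[
2K^2+2(a')^2=(K+a')^2+(K-a')^2\le2K^2 .
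\]
Equality would mean that $K\pm a'$ both have maximal square, which is impossible because $K$ is a vertex. So $(a')^2<0$, and the triple $(K,K,0)$ is isolated. Theorem \ref{thm:loc} gives $d(K)\le0$. Since $K^2$ is maximal and every basic class has $d\ge0$, the lemma follows.
\end{proof}

In particular, any two basic classes satisfy
\begin{equation}\label{equ:diff}
K\cdot(K'-K)=-\tfrac12(K-K')^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:3}]
Let $K_1,K_2$ be the endpoints of an edge of $\Pi(X)$. Put $m=(K_1+K_2)/2$ and $a=(K_1-K_2)/2$, and suppose that $a^2<0$. We must show that $a^2=-1$.

By Lemma \ref{lem:quadric} we have $m\cdot a=0$. An edge is a face of $\Pi(X)$, so two basic classes with midpoint $m$ both lie on it. They therefore have the form $m\pm\lambda a$. Since $(m+\lambda a)^2=m^2+\lambda^2a^2$ and $a^2\ne0$, Lemma \ref{lem:quadric} gives $\lambda=\pm1$. So the only other ordered pair of basic classes with sum $K_1+K_2$ is $(K_2,K_1)$, for which $a'=-a$.

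Write $a=ja_0$ with $j\ge1$ and $a_0$ primitive. The intersection form is unimodular, so we can choose $f$ with $a\cdot f=-j$. Then
\[
(a-f)^2-(-a-f)^2=4j>0,
\]
and the triple $(K_1,K_2,f)$ is isolated. Theorem \ref{thm:loc} gives $-j-j^2a_0^2\le0$, that is, $j|a_0^2|\le1$. As $a_0^2$ is a negative integer, we get $j=1$ and $a^2=-1$. This proves the first statement.

Now suppose that $c_1^2(X)<0$, and let $K$ be a vertex. The linear function $v\mapsto K\cdot v$ takes the value $c_1^2(X)$ at $K$ and the larger value $-c_1^2(X)$ at $-K\in\Pi(X)$. So it increases along some edge from $K$ to a vertex $K'$. By (\ref{equ:diff}) we have $(K-K')^2<0$, and hence $(K-K')^2=-4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
The square of a difference of basic classes is a multiple of $4$. So the hypothesis and Theorem \ref{thm:3} give $(K-K')^2\ge0$ for every edge of $\Pi(X)$.

Let $K$ be a vertex. By (\ref{equ:diff}), the linear function $v\mapsto K\cdot v$ does not increase along any edge leaving $K$. It therefore attains its maximum on $\Pi(X)$ at $K$, so that
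\[
K\cdot v\le K^2=c_1^2(X)\quad\text{for all }v\in\Pi(X).
\]
Taking convex combinations of the vertices gives $v'\cdot v\le c_1^2(X)$ for all $v,v'\in\Pi(X)$. Since $\Pi(X)=-\Pi(X)$, we conclude that $|v'\cdot v|\le c_1^2(X)$.
\end{proof}

\end{document}
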